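\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\mZ{{\mathbb Z}}
\def\mF{{\mathbb F}}
\def\grp#1{\langle #1\rangle}
\def\tm#1{\item[{\rm (#1)}]}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\inv}{Inv}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\WL}{WL}

\begin{document}

\title[Deep Weisfeiler-Leman algorithms for circulant graphs]{On the Deep Weisfeiler-Leman algorithms for circulant graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
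The Deep Weisfeiler-Leman algorithms form a general model of combinatorial isomorphism tests; in polynomial time they have the same power as Choiceless Polynomial Time. It is proved that, for infinitely many~$n$, such an algorithm needs time at least $2^{n^{c/\log\log n}}$ to recognize circulant graphs of order~$n$, or to test isomorphism between a circulant graph and an arbitrary graph, although both problems are in~P. On the other hand, a polynomial-time algorithm of this type is constructed that finds a canonical form of every circulant graph. Thus Choiceless Polynomial Time captures polynomial time on the class of circulant graphs, but does not define this class.
\end{abstract}

\maketitle

\section{Introduction}

The standard combinatorial test for graph isomorphism is the $m$-dimensional Weisfeiler-Leman algorithm (the $m$-dim $\WL$), which canonically colors the $m$-tuples of vertices. No fixed $m$ suffices for all graphs~\cite{CFI}. A much stronger model of combinatorial tests, the \emph{DeepWL algorithms}, was introduced by Grohe, Schweitzer, and Wiebking~\cite{GSW}. Such an algorithm repeatedly enlarges the input by new points representing pairs or equivalence classes of old points. It may perform any computation with the numerical output of the $2$-dim $\WL$, but cannot make an arbitrary choice among the points. Polynomial-time DeepWL algorithms decide exactly the properties definable in Choiceless Polynomial Time with counting (CPT), the logic of Blass, Gurevich, and Shelah~\cite{BGS}. In particular, they distinguish the Cai-F\"urer-Immerman graphs~\cite{DRR}. That CPT does not capture polynomial time was proved only recently, by means of a specially designed linear-consistency problem~\cite{OAI}; see~\cite{Lean} for stronger logics.

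A graph (directed or undirected) is \emph{circulant} if it is isomorphic to a Cayley graph of a cyclic group. Isomorphism of circulant graphs can be tested in polynomial time~\cite{EP04,Muz}, and so can the property of being circulant~\cite{EP04}. These results rest on permutation groups and Schur rings. As recounted in~\cite{WRP}, the question whether there is a purely combinatorial polynomial-time test arose in the mid-2000s, and it has been studied for the $m$-dim $\WL$. Circulant graphs of prime power order have $\WL$-dimension at most~$3$~\cite{Pon}. Wu and Ponomarenko~\cite{WP} proved that dimension $O(\log n)$ distinguishes any two nonisomorphic circulant graphs of order~$n$, and asked whether their bound survives if one of the two graphs is arbitrary. Wu, Ren, and Ponomarenko~\cite{WRP} showed that dimension $c\sqrt{\log n}$ can be necessary even when both graphs are circulant. This excludes the $m$-dim $\WL$ for fixed~$m$, but no other combinatorial algorithm.

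In the present paper we settle the question for the whole class of DeepWL algorithms. The answer depends on whether one or both of the graphs are known to be circulant.

\begin{theorem}\label{lower}
For infinitely many squarefree $n$, there are undirected graphs $X$ and~$X'$ of order~$n$ such that $X$ is circulant, $X'$ is not vertex-transitive, and every DeepWL algorithm that distinguishes $X$ from $X'$ takes time at least
$$
2^{\,n^{1/(18\ln\ln n)}}.
$$
The same time is needed to distinguish the disjoint unions $X\sqcup X$ and $X'\sqcup X$.
\end{theorem}

\begin{theorem}\label{upper}
There is a polynomial-time DeepWL algorithm which, given a circulant graph $X$ of order~$n$, finds a set $S(X)\subseteq\mZ_n$ such that $X\cong\cay(\mZ_n,S(X))$. Two circulant graphs $X$ and $Y$ of order $n$ are isomorphic if and only if $S(X)=S(Y)$.
\end{theorem}

In Theorem~\ref{upper}, no Cayley representation of $X$ is given to the algorithm. In the language of logic, the two theorems yield the following statement.

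\begin{corollary}\label{cpt}
CPT captures polynomial time on the class of circulant graphs. However, no class that contains all circulant graphs and consists of vertex-transitive graphs is definable in CPT.
\end{corollary}

Thus CPT is separated from polynomial time by a classical problem of algebraic graph theory, the recognition of circulant graphs. The $m$-dim $\WL$ is a DeepWL algorithm with running time $n^{O(m)}$. So a very special case of Theorem~\ref{lower} is that the $\WL$-dimension of $X$ is at least $n^{1/(19\ln\ln n)}$ for large~$n$, and the bound of~\cite{WP} does not extend to arbitrary graphs. Theorem~\ref{lower} says nothing about algorithms that make arbitrary choices, such as individualization-refinement with automorphism pruning.

Let us outline the proofs. For Theorem~\ref{upper}, we attach to each vertex at most $n$ \emph{frames}. A frame is a compatible choice of generators in certain sections of the unknown cyclic group. It is a compressed version of the base tuples of~\cite{WP}, of which there can be superpolynomially many, and is close to the multipliers of~\cite{EP15}. Every frame determines a Cayley graph of~$\mZ_n$, and a generalized multiplier in the sense of Muzychuk~\cite{Muz} shows that this graph is isomorphic to the input (Theorem~\ref{framecopy}). The algorithm constructs all frames at once and never constructs the isomorphisms.

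For Theorem~\ref{lower}, we encode a system of parity equations in the multipliers $\pm1$ of a circulant graph. The parity idea comes from~\cite{CFI}, and obstructions built from multipliers appear in~\cite{EP02,WRP}. The use of supports against choiceless computation goes back to~\cite{BGS,DRR}. From~\cite{OAI} we take the idea of placing a charge in a three-dimensional arrangement, in which a nonabelian symmetry group forces small supports. The symmetries there involve Heisenberg groups. We use instead wreath products with symmetric groups, which fit into the automorphism group of a circulant graph; no result of~\cite{OAI} is needed. Our equations live on a product of three hypercubes, in which every slice is repeated many times. Counting orbits shows that each point created by an algorithm depends on few slices (Theorem~\ref{support}). The charge can be moved away from these slices, and this gives an algebraic isomorphism at every step of the computation (Theorem~\ref{step}).

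Sections~\ref{sec:cc}--\ref{sec:circ} contain the background. Frames are studied in Section~\ref{sec:frames}. The lower bound is prepared in Sections~\ref{sec:graphs} and~\ref{sec:atlas}, which do not depend on Sections~\ref{sec:circ} and~\ref{sec:frames}.

\section{Coherent configurations}\label{sec:cc}
The facts recalled in this section can be found in~\cite{CP}.

\subsection{Definitions}
Let $\Omega$ be a finite set. For $s\subseteq\Omega^2$, denote by $s^*$ the converse relation and put $\alpha s=\{\beta:(\alpha,\beta)\in s\}$. A \emph{coherent configuration} $\cX$ on $\Omega$ is a partition of $\Omega^2$ into \emph{basis relations} such that the diagonal is a union of basis relations, the converse of a basis relation is a basis relation, and for basis relations $r,s,t$ the \emph{intersection number} $|\alpha r\cap\beta s^*|$ is the same for all $(\alpha,\beta)\in t$. We write $r(\alpha,\beta)$ for the basis relation containing $(\alpha,\beta)$.

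Unions of basis relations are called \emph{relations of}~$\cX$. A \emph{fiber} is a set whose diagonal is a basis relation. We call $\cX$ a \emph{scheme} if $\Omega$ is a fiber, and \emph{discrete} if all fibers are singletons. A scheme with at most two basis relations is \emph{trivial}. A \emph{partial parabolic} is a relation of $\cX$ that is an equivalence relation on a subset of~$\Omega$. If a group $K$ acts on~$\Omega$, its orbits on $\Omega^2$ form a coherent configuration $\inv(K)$.

\subsection{Closures and algebraic isomorphisms}
A \emph{structure} $\cA$ is a finite set with finitely many named binary relations on it; subsets are represented by their diagonals. The coarsest coherent configuration having all of them among its relations is denoted by $\WL(\cA)$. It is computed by the $2$-dim $\WL$, and its relations are invariant under $\aut(\cA)$. The \emph{point extension} $\cX_{\alpha,\beta}$ is the coarsest coherent configuration refining $\cX$ in which $\{\alpha\}$ and $\{\beta\}$ are fibers.

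An \emph{algebraic isomorphism} is a bijection between the basis relations of two coherent configurations that preserves the intersection numbers. It extends to all relations and preserves partial parabolics. If it takes each named relation of $\cA$ to the relation of $\cA'$ with the same name, then it induces an algebraic isomorphism from $\WL(\cA)$ onto $\WL(\cA')$.

\section{The DeepWL algorithms}\label{sec:dwl}

\subsection{The model}
The \emph{sketch} of a structure $\cA$ consists of a numbering of the basis relations of $\WL(\cA)$, the intersection numbers, and the list of basis relations in each named relation. The numbering is canonical \cite[Section~2]{GSW}, in the following sense.
\begin{enumerate}
\tm{Sk} If an algebraic isomorphism $\WL(\cA)\to\WL(\cA')$ preserves the named relations, then it preserves the numbering, and the two sketches are equal.
\end{enumerate}

A \emph{DeepWL algorithm} is a deterministic Turing machine attached to a current structure~$\cA$, which initially is the input. The machine sees only the sketch of~$\cA$. It can change $\cA$ by the following operations, whose arguments are specified by the numbers of basis relations:
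\begin{enumerate}
\tm{O1} give a name to a relation of $\WL(\cA)$, or drop a named relation;
\tm{O2} for a relation $r$ of $\WL(\cA)$, add each pair of $r$ as a new point, together with two named relations joining the pairs to their first and second entries;
\tm{O3} for a partial parabolic $e$ of $\WL(\cA)$, add each class of $e$ as a new point, together with a named relation joining the classes to their elements;
\tm{O4} delete a union of fibers of $\WL(\cA)$.
\end{enumerate}
The running time includes writing each sketch with the intersection numbers in unary. So it is at least the number of points of any structure that occurs. The algorithm \emph{distinguishes} two inputs if its runs on them differ. It never distinguishes isomorphic inputs.

In \cite[Section~3]{GSW}, the operations are (O1), (O2), and the contraction of the strongly connected components of a relation. A contraction is (O3) followed by (O1) and~(O4). Conversely, (O3) amounts to contracting copies of the points, and (O4) to isolating the points and contracting them to one dummy point. Thus the two versions simulate each other with polynomial overhead.

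\begin{theorem}[{\cite[Section~6]{GSW}}]\label{gsw}
A property of graphs is decidable by a polynomial-time DeepWL algorithm if and only if it is definable in CPT.
\end{theorem}

\subsection{Standard constructions}\label{tools}
Let $k$ be a constant and $W$ a named set of points. By (O2), the $k$-tuples over $W$ can be added as nested pairs, and so $k$-ary relations on $W$ can be stored. From stored relations, one can construct in polynomial time any relation defined by a first-order formula with $k$ variables ranging over~$W$. One can also run the $2$-dim $\WL$ with a bounded number of individualized points, for all choices of these points simultaneously, and compare the resulting colors. These are special cases of the simulation underlying Theorem~\ref{gsw}, and we use them freely in Subsection~\ref{computing}.

\section{Circulant schemes}\label{sec:circ}
In this and the next section, $G=\mZ_n$ is written additively, $G_d$ is its subgroup of order~$d$, and $|H|_p$ is the order of the Sylow $p$-subgroup of a group~$H$.

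\subsection{Definitions}
A scheme $\cX$ on $G$ is \emph{circulant} if its basis relations are invariant under translations. It is \emph{normal} if the translations form a normal subgroup of the group $\aut(\cX)$ of all permutations preserving each basis relation. The \emph{basic set} of $g\in G$ is $[g]=\{g':r(0,g')=r(0,g)\}$. A subgroup $H$ is an \emph{$\cX$-group} if it is a union of basic sets, that is, if the congruence $e(H)$ modulo $H$ is a relation of~$\cX$. Sums and intersections of $\cX$-groups are $\cX$-groups. So are the group generated by $[g]$ and the group $\rad[g]=\{u:[g]+u=[g]\}$. For $\cX$-groups $L\le U$, the \emph{$\cX$-section} $U/L$ carries a circulant scheme $\cX_{U/L}$, whose basic sets are the images of the basic sets contained in~$U$.

By Schur's theorem on multipliers \cite[Theorem~23.9]{Wie}, $\mu[g]=[\mu g]$ for every integer $\mu$ coprime to~$n$. For $s=r(0,g)$, put $s^{(\mu)}=r(0,\mu g)$. If $\mu$ is a prime, the adjacency matrix of $s^{(\mu)}$ is congruent modulo $\mu$ to the $\mu$th power of that of~$s$. Hence for $1\le\mu\le n$ coprime to~$n$, the map $s\mapsto s^{(\mu)}$ can be computed from the intersection numbers in polynomial time. Schur's theorem also shows that $\rad[g]$ is the same for all generators $g$ of~$G$; it is called the \emph{radical} of~$\cX$.

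\subsection{Schemes with trivial radical}
The following statement combines \cite[Theorems~4.1(2) and~4.2(1)]{EP13} and \cite[Lemma~4.3(1)]{WP}, all of which come from~\cite{EP03}.

\begin{theorem}\label{structure}
Let $\cY$ be a circulant scheme with trivial radical over a group~$H$. Then $H=N\times T_1\times\cdots\times T_k$ for some $\cY$-groups, the basic sets of $\cY$ are the products of the basic sets of the factors, each $\cY_{T_i}$ is trivial, and $\cY_N$ is normal with trivial radical. The basic sets of $\cY_N$ are the orbits of a subgroup of $\aut(N)$, and $(\cY_N)_{0,g}$ is discrete for a generator $g$ of~$N$.
\end{theorem}

\begin{lemma}\label{cycles}
In the notation of Theorem~\ref{structure}, every full cycle in $\aut(\cY_N)$ is a translation.
\end{lemma}
\begin{proof}
Let $N=\mZ_\nu$. By normality, the cycle has the form $x\mapsto ax+b$, and $a[1]=[1]$. It induces a full cycle on every quotient of~$N$. Hence $a\equiv1$ modulo each prime dividing~$\nu$, and modulo $4$ if $4\mid\nu$. The units with these properties form a cyclic group, whose subgroups of prime order are of the form $1+(\nu/p)\mZ_\nu$ with $p^2\mid\nu$. If $a\ne1$, then $[1]$ is invariant under multiplication by one of these subgroups. Since $[1]$ consists of units, $\nu/p\in\rad[1]$, a contradiction.
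\end{proof}

\subsection{Digits}
A \emph{digit} is a prime power $d>1$ dividing~$n$. It is a digit \emph{of} a section $U/L$ if it divides $|U|$ but not $|L|$. We call $d$ \emph{regular} if it is the digit of an $\cX$-section of prime order.

Let $U\ne0$ be an $\cX$-group. Denote by $U^\sharp$ the set of elements of $U$ lying in no smaller $\cX$-group, and by $L_U$ the radical of~$\cX_U$. Then $L_U<U$, and the scheme $\cX_{U/L_U}$ has trivial radical. Apply Theorem~\ref{structure} to it, and denote by $C_U$ the product of $N$ and the factors $T_i$ of prime order. The factors have pairwise coprime orders, so the preimage in $U$ of any subgroup of $C_U$ is an $\cX$-group. Let $\pi_U:U\to C_U$ be the projection.

\begin{lemma}\label{principal}
Let $U\ne0$ be an $\cX$-group.
\begin{enumerate}
\tm{1} A digit $p^j$ of $U/L_U$ is regular if and only if $p$ divides $|C_U|$.
\tm{2} If $u\in U^\sharp$, then $\pi_U(u)$ generates $C_U$, and $u\in[g]$ for every generator $g$ of $U$ with $\pi_U(g)=\pi_U(u)$.
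\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $L=L_U$. If $p$ divides $|C_U|$, then $(G_{p^j}+L)/(G_{p^{j-1}}+L)$ is an $\cX$-section of order~$p$. Otherwise, $p^j$ is a digit of a factor $T_i=M/L$ of composite order. Suppose that it is also the digit of an $\cX$-section $H/H'$ of order~$p$. Then $(M\cap H')+L$ has index $p$ in $(M\cap H)+L$. Both are $\cX$-groups between $L$ and~$M$, which is impossible since $\cX_{M/L}$ is trivial.

(2) If $\pi_U(u)$ did not generate $C_U$, or if the projection of $u$ to some $T_i\ne0$ were zero, then $u$ would lie in a smaller $\cX$-group. So the images of $u$ and $g$ lie in the same basic set of $\cX_{U/L}$. Thus $u\in[g]+L=[g]$.
\end{proof}

A generator $g$ as in statement~(2) always exists. Therefore $L_U=\rad[u]$ for every basic set $[u]$ generating~$U$. It follows that the intersection numbers of $\cX$ determine, in polynomial time, the orders of all $\cX$-groups~$U$, the relations $e(U)$ and $e(L_U)$, the regular digits, and the numbers $|C_U|$.

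\section{Frames of a circulant scheme}\label{sec:frames}
Throughout this section, $\cX$ is a circulant scheme over~$G$.

\subsection{Frames}
Let $d$ be a regular digit and $p$ its prime divisor. Among the $\cX$-groups $U$ of order divisible by~$d$, take one with the least $|L_U|_p$, breaking ties by~$|U|$. Denote it by~$U_d$, and put $L_d=L_{U_d}$ and $H_d=G_d+L_d$. Thus
\begin{equation}\label{minimal}
|L_d|_p\le|L_U|_p\quad\text{whenever $d$ divides $|U|$.}
\end{equation}
Taking here the smallest such~$U$, we see that $|L_d|_p<d$. By Lemma~\ref{principal}(1), $H_d/L_d$ is a nontrivial $p$-subgroup of $C_{U_d}$. In particular, $H_d$ and $G_{d/p}+L_d$ are $\cX$-groups.

We say that $d$ is \emph{linked} if $|L_d|_p<d/p$. In this case $d/p$ is a regular digit, and $|L_{d/p}|_p\le|L_d|_p$ by~\eqref{minimal}. Moreover, $p^2$ divides $|H_d/L_d|$, so $H_d/L_d$ lies in the normal factor $N$ of $U_d/L_d$.

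A \emph{frame} $F$ consists of a point $\alpha\in G$ and sets
$$
F_d=\alpha+g_d+L_d,\qquad d\text{ a regular digit},
$$
where $g_d$ is an element of order $d$ and
\begin{equation}\label{link}
pg_d-g_{d/p}\in L_d\quad\text{if $d$ is linked.}
\end{equation}
This condition depends only on $\alpha$ and the sets $F_d$ and $F_{d/p}$. Frames exist: take $g_d=n/d$. A \emph{partial frame} is defined in the same way for the regular digits below a given bound.

\begin{lemma}\label{count}
For each bound, there are at most $n^2$ partial frames.
\end{lemma}
\begin{proof}
Choose $\alpha$, and then the sets $F_d$ in increasing order of~$d$. If $d$ is not linked, then $|H_d/L_d|=p$. If it is, then \eqref{link} prescribes the $p$-fold multiple of $g_d+L_d$ in the cyclic group $H_d/L_d$. In both cases there are at most $p$ choices for~$F_d$. The product of these primes over all digits is~$n$.
\end{proof}

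Fix a frame $F$ and elements $g_d$ representing it. Put $g_d=n/d$ for the nonregular digits, and $g_1=0$. For an $\cX$-group $U\ne0$, the element $g_U=\sum_p g_{|U|_p}$ generates~$U$. We set
$$
s_U(F)=r(\alpha,\alpha+g_U).
$$
The next lemma describes this relation without using addition in~$G$ or the representatives~$g_d$. For a prime $p$ dividing $|C_U|$, let $U^{p}$ be the sum of $L_U$ and the Hall $p'$-subgroup of~$U$. It is an $\cX$-group.

\begin{lemma}\label{color}
The relation $s_U(F)$ equals $r(\alpha,\beta)$ for every $\beta\in\alpha+U^\sharp$ such that $\beta+U^{p}$ meets $F_{|U|_p}$ for all primes $p$ dividing $|C_U|$. At least one such $\beta$ exists.
\end{lemma}
\begin{proof}
Let $u=\beta-\alpha\in U^\sharp$ and $d=|U|_p$. The set $\beta+U^p$ meets $F_d$ if and only if $u-g_d\in U^p+L_d$. By~\eqref{minimal}, the latter group has the same Sylow $p$-subgroup as~$L_U$, and it contains the $p'$-component of~$u$. So the condition says that the $p$-components of $u$ and $g_U$ are congruent modulo~$L_U$. It holds for all $p$ dividing $|C_U|$ if and only if $\pi_U(u)=\pi_U(g_U)$. This is true for $u=g_U$, and implies $u\in[g_U]$ by Lemma~\ref{principal}(2).
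\end{proof}

\subsection{The coloring defined by a frame}
We define a map $\chi_F$ from $\mZ_n$ to the set of basis relations. Let $\chi_F(0)$ be the diagonal. For $x\ne0$, let $U$ be the $\cX$-group with $x\in U^\sharp$, and write
\begin{equation}\label{lambda}
x=\lambda\sum_{p\mid n} n/|U|_p,\qquad\lambda\in\mZ.
\end{equation}
By Lemma~\ref{principal}(2), $\lambda$ is coprime to $|C_U|$. Let $\mu$ be the least positive integer coprime to $n$ with $\mu\equiv\lambda\pmod{|C_U|}$, and put $\chi_F(x)=s_U(F)^{(\mu)}$. Note that $\chi_F$ can be computed from the intersection numbers and the family $(s_U(F))_U$.

\begin{theorem}\label{framecopy}
For every frame $F$, there is a bijection $f:\mZ_n\to G$ such that $r(f(x),f(x'))=\chi_F(x'-x)$ for all $x,x'$.
\end{theorem}
\begin{proof}
Each $x\in\mZ_n$ has a unique expansion $x=\sum_d x_d\,n/d$ over all digits, where $0\le x_d<p$ if $d$ is a power of~$p$. Put
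$$
f(x)=\alpha+\sum_d x_dg_d.
$$
Let $x\ne x'$, and let $U,\lambda,\mu$ be associated with $x'-x$ as above. We claim that
\begin{equation}\label{difference}
f(x')-f(x)\equiv\lambda g_U\pmod{L_U}.
\end{equation}

Fix a prime $p$, and let $|U|_p=p^j$. First we verify that
\begin{equation}\label{chain}
pg_{p^i}\equiv g_{p^{i-1}}\pmod{L_U},\qquad 1\le i\le j.
\end{equation}
If $p^{i-1}$ divides $|L_U|$, then both sides lie in~$L_U$. Otherwise $p^i$ and $p^{i-1}$ are digits of $U/L_U$, and by Lemma~\ref{principal}(1) both or neither are regular. If neither is, the two sides are equal. If both are, then $|L_{p^i}|_p\le|L_U|_p<p^{i-1}$ by~\eqref{minimal}. So $p^i$ is linked, and \eqref{chain} follows from~\eqref{link}.

Since $x'-x\in U$, we have $x'_{p^i}=x^{}_{p^i}$ for $i>j$. Put $\lambda_p=\sum_{i\le j}(x'_{p^i}-x^{}_{p^i})p^{j-i}$. The $p$-component of $x'-x$ is $\lambda_p\,n/p^j$, whence $\lambda_p\equiv\lambda\pmod{p^j}$. By~\eqref{chain}, the $p$-component of $f(x')-f(x)$ is congruent to $\lambda_pg_{p^j}=\lambda g_{p^j}$ modulo~$L_U$. This proves~\eqref{difference}.

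The element $\lambda g_U$ has the same order as $x'-x$, so it lies in~$U^\sharp$. By Lemma~\ref{principal}(2), it belongs to $[\mu g_U]$, which is a union of cosets of~$L_U$. Now \eqref{difference} gives
$$
r(f(x),f(x'))=r(0,\mu g_U)=\chi_F(x'-x).
$$
This relation is not the diagonal, so $f$ is injective.
\end{proof}

\subsection{Computing the frames}\label{computing}
Let the input be a graph $X$ with $\WL(X)=\cX$. The group structure on the vertices is used only in the analysis.

\begin{lemma}\label{multiply}
For each linked digit $d$, a DeepWL algorithm can construct in polynomial time the relation
$$
M_d=\{(\alpha,\beta,\gamma):\ \beta-\alpha\in H_d,\ \ \gamma-\alpha\in p(\beta-\alpha)+L_d\}.
$$
\end{lemma}
\begin{proof}
Add the classes of $e(L_d)$ as points. For an $\cX$-group $H\ge H_d$, those inside any one class of $e(H)$ carry a copy of the scheme $\cY=\cX_{H/L_d}$. Call $H$ \emph{suitable} if some two-point extension of $\cY$ is discrete and all full cycles in $\aut(\cY)$ generate the same group. By Theorem~\ref{structure} and Lemma~\ref{cycles}, the preimage of the normal factor of $U_d/L_d$ is suitable.

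The first condition is tested as in Subsection~\ref{tools}. Suppose that $\cY_{\xi,\eta}$ is discrete. Then an automorphism of $\cY$ taking $(\xi,\eta)$ to $(\xi',\eta')$ exists if and only if the canonical colorings of the two extensions agree. In this case it is unique and matches points of equal color. So the automorphisms of all copies of $\cY$, indexed by the quadruples $(\xi,\eta,\xi',\eta')$, are described by one relation of arity~$6$ that the algorithm can construct. Their first $n$ powers are obtained by repeated composition. This identifies the full cycles and tests the second condition.

Take the suitable $H$ of least order. The translation by a generator of $H/L_d$ is a full cycle in $\aut(\cY)$. Hence the powers of the full cycles are exactly the translations. Finally, $(\alpha,\beta,\gamma)\in M_d$ if and only if $(\alpha,\beta)\in e(H_d)$ and some translation takes $\alpha+L_d$ to $\beta+L_d$, while its $p$th power takes $\alpha+L_d$ to $\gamma+L_d$.
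\end{proof}

\begin{theorem}\label{list}
A DeepWL algorithm can find in polynomial time the set of all maps $\chi_F$, where $F$ runs over the frames.
\end{theorem}
\begin{proof}
Add the classes of all relations $e(L_d)$ as points. We create a point for each partial frame, starting with the vertices $\alpha$ and going through the regular digits in increasing order. The candidates for $F_d$ are the classes of $e(L_d)$ that lie in $\alpha+H_d$ but not in $\alpha+G_{d/p}+L_d$. For linked $d$, we have $|L_{d/p}|_p\le|L_d|_p$, and so \eqref{link} holds if and only if $(\alpha,\beta,\gamma)\in M_d$ for some $\beta\in F_d$ and $\gamma\in F_{d/p}$. Thus the pairs consisting of a partial frame and an admissible set $F_d$ form a first-order definable relation. We add them by~(O2), and record the point $\alpha$ and the chosen sets of each new partial frame in named relations. By Lemma~\ref{count}, all variables range over a set of $O(n^2\log n)$ points.

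By Lemma~\ref{color}, for each $U$ and each basis relation $s$, the set of frames with $s_U(F)=s$ is first-order definable. After naming all these sets, the machine reads from the sketch which families $(s_U(F))_U$ occur. From each family it computes~$\chi_F$.
\end{proof}

\section{A circulant graph and its twist}\label{sec:graphs}
In this and the next section, $m$ is a sufficiently large even integer and
$$
h=\bigl\lfloor 2^m/(7(m+1))\bigr\rfloor.
$$

\subsection{The product of three cubes}
Let $Q=\{0,1\}^m$ be the $m$-cube, and let $\Gamma=Q\times Q\times Q$ be the $3m$-cube. Its set of directions $I=\{1,\ldots,3m\}$ is split into three parts of size~$m$, and $j(i)\in\{1,2,3\}$ denotes the part containing~$i$. A vertex $w\in\Gamma$ has coordinates $w_i\in\{0,1\}$, $i\in I$, and components $w^1,w^2,w^3\in Q$. A \emph{slice} is a subcube $\{w:w^j=a\}$ with $a\in Q$.

Let $\cC$ be the additive group of $\mF_2$-valued functions on the edges of~$\Gamma$. For $t\in\cC$, denote by $t(w,i)$ its value on the edge at $w$ in direction~$i$, and put $\partial t(w)=\sum_i t(w,i)$. Let $\cK=\ker\partial$ be the cycle space of~$\Gamma$, and let $\cK_{j,a}\le\cK$ be the cycle space of the slice $w^j=a$. Let $\delta:\Gamma\to\mF_2$ be the indicator of the vertex~$0$.

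Call a set $Y\subseteq Q$ \emph{small} if $|Y|<2^m/(m+1)$; every set of size at most $6h$ is small. For small $Y$, the graph $Q-Y$ has a unique component $D(Y)$ with more than $2^{m-1}$ vertices. Indeed, at least $|A|$ edges leave any set $A\subseteq Q$ with $|A|\le2^{m-1}$ \cite{Har}. If all components were of this size, we would have $2^m-|Y|\le m|Y|$.

Let $\cC(Y)$ consist of all $t\in\cC$ supported on edges with both ends in $D(Y)^3$, and put
$$
\cK(Y)=\cK\cap\cC(Y),\qquad
\cT(Y)=\{t\in\cC:\ \partial t=\delta\text{ outside }D(Y)^3\}.
$$

\begin{lemma}\label{cube}
Let $Y\subseteq Z$ be small sets. Then
\begin{enumerate}
\tm{1} $\cC(Z)\le\cC(Y)$ and $\cT(Z)\subseteq\cT(Y)$,
\tm{2} $\cT(Y)$ is a coset of $\cK+\cC(Y)$, and in particular is not empty,
\tm{3} $\cK(Y)$ is contained in the sum of the groups $\cK_{j,a}$ with $a\notin Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement~(1) holds because $D(Z)\subseteq D(Y)$. A path from $0$ to a vertex of $D(Y)^3$ defines an element of $\cT(Y)$. Since $D(Y)^3$ is connected, $\partial\cC(Y)$ consists of all functions of even weight supported on it. Every $\partial t$ has even weight. So $\partial t$ vanishes outside $D(Y)^3$ if and only if $t\in\cK+\cC(Y)$, which proves~(2).

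The group $\cK(Y)$ is generated by the closed walks in $D(Y)^3$. Two consecutive steps in different factors can be interchanged by adding a $4$-cycle on which the third component is constant. After sorting the steps, the walk splits into three closed walks, each moving in one factor only. Each of these $4$-cycles and walks lies in a slice $w^j=a$ with $a\in D(Y)$. This proves~(3).
\end{proof}

\subsection{The construction}
Let $p^{}_i,p'_i$ $(i\in I)$ be the first $6m$ odd primes. For $j=1,2,3$, choose a prime $q_j$ between $2^{m+j-1}$ and $2^{m+j}$. Put
$$
V=\prod_{i\in I}\mZ_{p_i}\times\prod_{j=1}^3\mZ_{q_j}\times\prod_{i\in I}\mZ_{p'_i},
$$
and choose a prime $P$ between $20m|V|$ and $40m|V|$. All these primes are distinct, so the group $V\times\mZ_P$ is cyclic of squarefree order~$n$. By the prime number theorem, $\ln n=(12+o(1))m\ln m$. Hence $\ln h=(\ln2/12+o(1))\ln n/\ln\ln n$, and for large~$m$,
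\begin{equation}\label{size}
h\ge n^{1/(18\ln\ln n)}.
\end{equation}

We write the elements of $V$ as $v=(x,y,z)$. Define $\bar x\in\Gamma$ by the condition that $\bar x_i=0$ if and only if $x_i=0$. Given a function $c:\Gamma\to\mF_2$, define relations $s_1,\ldots,s_{3m+1}$ on~$V$ as follows. For $i\in I$, the pair $(v,v')$ belongs to $s_i$ if
$$
x'_i\ne x^{}_i,\qquad x'_k=x^{}_k\ \text{ for }k\ne i,\qquad
y'_j=y^{}_j\ \text{ for }j\ne j(i),\qquad z'_i=z^{}_i.
$$
It belongs to $s_{3m+1}$ if $x'=x$, $y'=y$, and
\begin{equation}\label{parity}
z'_i-z^{}_i=(-1)^{u_i}\ \text{ for all }i\in I,\quad\text{where }u_i\in\mF_2\text{ and }\sum_{i\in I}u_i=c(\bar x).
\end{equation}
These relations are irreflexive and symmetric; for the last one, recall that $3m$ is even. For $v\ne v'$, put
$$
B(v,v')=\{0\}\cup\{\pm i:\ (v,v')\in s_i\}\subseteq\mZ_P.
$$
Let $X_c$ be the graph on $V\times\mZ_P$ in which $(v,\tau)$ and $(v',\tau')$ are adjacent if either $v=v'$ and $\tau'-\tau\notin\{0,\pm1\}$, or $v\ne v'$ and $\tau'-\tau\in B(v,v')$. For $c=0$ all relations are invariant under translations, so $X_0$ is circulant.

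\begin{theorem}\label{intransitive}
The graph $X_\delta$ is not vertex-transitive.
\end{theorem}
\begin{proof}
First we show that every automorphism induces a permutation of $V$ preserving all~$s_i$. Two vertices in the same block $\{v\}\times\mZ_P$ have at least $P-6$ common neighbors. Two vertices in different blocks have at most $2(6m+3)|V|<P-6$. So the blocks are permuted. Each of them induces the complement of a $P$-cycle. Thus the automorphism has the form
$$
(v,\tau)\mapsto(g(v),\varepsilon_v\tau+a_v),\qquad\varepsilon_v=\pm1.
$$
Let $v\ne v'$, $B=B(v,v')$, and $B'=B(g(v),g(v'))$. Since $0\in B$, the element $(\varepsilon_{v'}-\varepsilon_v)\tau+a_{v'}-a_v$ lies in $B'\ne\mZ_P$ for all~$\tau$. Therefore $\varepsilon_{v'}=\varepsilon_v$, and $B'=B+a_{v'}-a_v$. The elements of both $B$ and $B'$ sum to zero, and $0<|B|<P$. Hence $a_{v'}=a_v$ and $B'=B$, as claimed.

Call $v\in V$ \emph{good} if there are pairs $(v^{}_w,v'_w)\in s_{3m+1}$, $w\in\Gamma$, such that $v_0=v$ and
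$$
(v^{}_w,v^{}_{\tilde w}),\ (v'_w,v'_{\tilde w})\in s_i\quad\text{for each edge $\{w,\tilde w\}$ in direction $i$.}
$$
This property is preserved by the permutations~$g$. It suffices to prove that $v=(x,y,z)$ is good if and only if $x\ne0$.

Let $v$ be good, and let $x(w)$ be the first component of~$v_w$. By the definition of the relations $s_i$, the entry $x(w)_i$ depends only on $w_i$ and takes two distinct values. So the map $w\mapsto x(w)$ is injective. The number $u_i(w)$ associated by~\eqref{parity} with $(v^{}_w,v'_w)$ does not depend on~$w_i$. Consequently,
$$
\sum_{w\in\Gamma}\delta\bigl(\overline{x(w)}\bigr)=\sum_{i\in I}\sum_{w\in\Gamma}u_i(w)=0.
$$
At most one term on the left is nonzero, so all terms vanish. Thus $x\ne0$.

Conversely, let $x\ne0$. For each $i$, choose a nonzero $\tilde x_i\ne x_i$ in $\mZ_{p_i}$. Let $x(w)_i$ be $x_i$ if $w_i=0$, and $\tilde x_i$ otherwise. Then $x(w)\ne0$ for all~$w$. The points $v_w=(x(w),y,z)$ and $v'_w=(x(w),y,z+(1,\ldots,1))$ show that $v$ is good.
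\end{proof}

\subsection{Automorphisms}
Permutations of $V$ will act on $V\times\mZ_P$ through the first factor. The group $\cC$ acts on $V$ by the rule
$$
(x,y,z)^t=(x,y,\tilde z),\qquad \tilde z_i=(-1)^{t(\bar x,i)}z_i.
$$
Since $t(\bar x,i)$ does not depend on $x_i$, this action preserves $s_i$ for $i\in I$. It adds $\partial t(\bar x)$ to the sum in~\eqref{parity}. Therefore
\begin{equation}\label{gauge}
t\ \text{ is an isomorphism from $X_0$ to $X_{\partial t}$.}
\end{equation}
In particular, $\cK$ acts on $X_0$ by automorphisms.

A \emph{label} is a triple $\ell=(j,a,b)$ with $j\in\{1,2,3\}$, $a\in Q$, and $b\in\mZ_{q_j}$. For $\kappa\in\cK_{j,a}$, let $\kappa_\ell$ act as $\kappa$ on the points with $y_j=b$, and identically on the others. Put $\cK_\ell=\{\kappa_\ell:\kappa\in\cK_{j,a}\}$. Finally, let $\Sigma$ be the direct product of the groups $\sym(\mZ_{q_j})$ over all pairs $(j,a)$. An element $\sigma=(\sigma_{j,a})$ acts on the labels by applying $\sigma_{j,a}$ to the last entry of $(j,a,b)$. It acts on $V$ by applying $\sigma_{j,\bar x^j}$ to $y_j$ for $j=1,2,3$.

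\begin{lemma}\label{wreath}
The groups $\cK_\ell$ and $\Sigma$ act on $X_0$ by automorphisms. Moreover,
\begin{enumerate}
\tm{1} $\cK_{(j,a,b)}$ moves only points with $\bar x^j=a$ and $y_j=b$,
\tm{2} $\sigma^{-1}\cK_\ell\,\sigma=\cK_{\ell^\sigma}$ for all $\sigma\in\Sigma$,
\tm{3} each $\kappa\in\cK_{j,a}$ acts as the product of the $\kappa_{(j,a,b)}$ over all $b\in\mZ_{q_j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell=(j,a,b)$. If $j(i)=j$, then $\kappa_\ell$ changes none of $x,y,z_i$, and so preserves~$s_i$. In all other relations, including $s_{3m+1}$, the two ends of a pair have the same~$y_j$. On such a pair $\kappa_\ell$ acts as $\kappa$ or identically. Next, whenever the definition of one of our relations requires $y'_j=y^{}_j$, it also requires that $x$ and $x'$ agree in the $j$th part of~$I$. Hence $\Sigma$ preserves all of them. Statements (1) and~(3) hold by definition. Statement~(2) follows from~(1), because $\sigma$ commutes with~$\kappa$.
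\end{proof}

\section{Supports and atlases}\label{sec:atlas}

\subsection{Supports}
Call a structure \emph{reachable} if it is obtained from $X_0$ by a sequence of operations (O1)--(O4) in which no structure has more than $2^h$ points. The group $\aut(X_0)$ acts on it by automorphisms, through the natural action on pairs and classes. For a point~$\alpha$, put
$$
\supp(\alpha)=\{\ell:\ \cK_\ell\text{ does not fix }\alpha\}.
$$

\begin{theorem}\label{support}
For every $\cK$-orbit $O$ of points of a reachable structure, there is a set $Z\subseteq Q$ with $|Z|\le h$ such that $\cK(Z)$ acts trivially on~$O$.
\end{theorem}
\begin{proof}
We show by induction on the number of operations that $|\supp(\alpha)|\le h$ for all points~$\alpha$. A vertex of $X_0$ has at most three labels in its support by Lemma~\ref{wreath}(1). An automorphism that fixes an element of a class of an invariant equivalence relation fixes the class. So the support of a point created by (O3) lies in the support of an old point.

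Let $\alpha$ be created by~(O2). Its support is the union of two old supports, and so has size at most~$2h$. Let $k_{j,a}$ be the number of labels $(j,a,b)$ in it. Then $k_{j,a}\le2h\le q_j/2$. By Lemma~\ref{wreath}(2), $\supp(\alpha^\sigma)=\supp(\alpha)^\sigma$ for all $\sigma\in\Sigma$. Therefore
$$
2^h\ge|\alpha^\Sigma|\ge\prod_{j,a}\binom{q_j}{k_{j,a}}\ge\prod_{j,a}2^{k_{j,a}}=2^{|\supp(\alpha)|},
$$
which completes the induction.

Now take $\alpha\in O$, and let $Z$ be the set of middle entries of the labels in $\supp(\alpha)$. By Lemma~\ref{wreath}(3), the groups $\cK_{j,a}$ with $a\notin Z$ fix~$\alpha$. By Lemma~\ref{cube}(3), so does $\cK(Z)$. Since $\cK$ is abelian, $\cK(Z)$ fixes every point of~$O$.
\end{proof}

\subsection{Atlases}
Let $\cA$ and $\cA'$ be structures with the same relation names, and let $\cK$ act on $\cA$ by automorphisms. Below, an orbit means a $\cK$-orbit of points of~$\cA$. Let $k\le2h$. An \emph{atlas of width $k$} from $\cA$ to $\cA'$ assigns to each orbit $O$ a set $O'$ of points of~$\cA'$, a set $Y_O\subseteq Q$ with $|Y_O|\le k$, and bijections
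$$
f_t:O\to O',\qquad t\in\cT(Y_O).
$$
The sets $O'$ must partition the points of $\cA'$, and the following conditions must hold:
\begin{enumerate}
\tm{A1} $f_{t+\kappa+\gamma}(\alpha)=f_t(\alpha^\kappa)$ for all $\alpha\in O$, $t\in\cT(Y_O)$, $\kappa\in\cK$, and $\gamma\in\cC(Y_O)$;
\tm{A2} for all orbits $O_1,O_2$, all $t\in\cT(Y_{O_1}\cup Y_{O_2})$, and all relations $r$ of $\cA$ and $r'$ of $\cA'$ with the same name,
$$
(\alpha,\beta)\in r\ \Leftrightarrow\ (f_t(\alpha),f_t(\beta))\in r',\qquad\alpha\in O_1,\ \beta\in O_2.
$$
\end{enumerate}
Lemma~\ref{cube}(1),(2) and (A1) imply the following rule for changing~$t$.
\begin{enumerate}
\tm{A3} For any $t,t'\in\cT(Y_{O_1}\cup Y_{O_2})$, there is $\kappa\in\cK$ such that $f_{t'}(\alpha)=f_t(\alpha^\kappa)$ for all $\alpha\in O_1\cup O_2$.
\end{enumerate}
In particular, in the presence of (A1), it is enough to check (A2) for one $t$ for each pair of orbits.

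\begin{lemma}\label{start}
There is an atlas of width $h$ from $X_0$ to $X_\delta$.
\end{lemma}
\begin{proof}
All points of an orbit $O$ have the same $w=\bar x$. Put $Y_O=\{w^1,w^2,w^3\}$, and for $t\in\cT(Y_O)$ put $f_t(\alpha)=\alpha^t$ and $O'=O^t$. Since $w\notin D(Y_O)^3$, the group $\cC(Y_O)$ acts trivially on the points with $\bar x=w$. This gives (A1) and shows that $O'$ does not depend on~$t$. All orbits with the same $w$ can use the same~$t$, which permutes the points with $\bar x=w$. So the sets $O'$ form a partition. Finally, the neighbors of a vertex of $X_c$ depend on $c$ only through the value $c(\bar x)$. As $\partial t(w)=\delta(w)$, condition (A2) follows from~\eqref{gauge}.
\end{proof}

\begin{lemma}\label{sketch}
If there is an atlas of width $h$ from $\cA$ to $\cA'$, then their sketches are equal. Moreover, {\rm(A2)} holds for every relation $r$ of $\WL(\cA)$ and the relation $r'$ of $\WL(\cA')$ with the same numbers of basis relations.
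\end{lemma}
\begin{proof}
For a basis relation $s\subseteq O_1\times O_2$ of $\inv(\cK)$, let $s'\subseteq O'_1\times O'_2$ be its image under $f_t$, where $t\in\cT(Y_{O_1}\cup Y_{O_2})$. By~(A3), $s'$ does not depend on~$t$. The relations $s'$ partition the set of pairs of points of~$\cA'$.

For any three orbits, there is $t\in\cT(Y_{O_1}\cup Y_{O_2}\cup Y_{O_3})$. Then $f_t$ is a bijection from $O_1\cup O_2\cup O_3$ onto $O'_1\cup O'_2\cup O'_3$ that takes each $s$ on this set to~$s'$. Each axiom of a coherent configuration and each intersection number involves at most three orbits. Hence the relations $s'$ form a coherent configuration, and $s\mapsto s'$ is an algebraic isomorphism. By~(A2), it preserves the named relations. So it induces an algebraic isomorphism $\WL(\cA)\to\WL(\cA')$, and both statements follow from~(Sk).
\end{proof}

\begin{lemma}\label{shrink}
Let $\cA$ be reachable. If there is an atlas of width $2h$ from $\cA$ to~$\cA'$, then there is one of width~$h$.
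\end{lemma}
\begin{proof}
Fix an orbit $O$. Let $Y=Y_O$, and let $Z=Z_O$ be given by Theorem~\ref{support}. Let $t\in\cT(Z)$. The set $\cT(Y\cup Z)$ is a nonempty union of cosets of $\cK$ inside $\cT(Z)=t+\cC(Z)+\cK$. So there is $\gamma\in\cC(Z)$ with $t+\gamma\in\cT(Y\cup Z)$. Put
$$
\tilde f_t=f_{t+\gamma}.
$$
If $\gamma'$ is another choice, then $\gamma+\gamma'=\kappa+\gamma''$ for some $\kappa\in\cK$ and $\gamma''\in\cC(Y\cup Z)$. Here $\kappa\in\cK\cap\cC(Z)=\cK(Z)$ acts trivially on~$O$. By~(A1), $f_{t+\gamma'}=f_{t+\gamma}$, so $\tilde f_t$ is well defined.

For $\kappa\in\cK$ and $\gamma_1\in\cC(Z)$, we have $\tilde f_{t+\kappa+\gamma_1}(\alpha)=f_{t+\gamma+\kappa}(\alpha)=\tilde f_t(\alpha^\kappa)$. This is (A1) for the sets $Z_O$ and the maps~$\tilde f_t$. Given two orbits, choose
$$
t\in\cT(Y_{O_1}\cup Y_{O_2}\cup Z_{O_1}\cup Z_{O_2});
$$
the union has size at most~$6h$. For this $t$, we have $\tilde f_t=f_t$ on both orbits. Thus (A2) holds for one~$t$, and hence for all.
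\end{proof}

\begin{theorem}\label{step}
Suppose that there is an atlas of width $h$ from $\cA$ to~$\cA'$. Apply the same operation to both structures, and assume that the result for $\cA$ is reachable. Then there is an atlas of width $h$ between the resulting structures.
\end{theorem}
\begin{proof}
By Lemma~\ref{shrink}, an atlas of width $2h$ suffices. We keep the atlas on the old orbits. For (O1), the statement follows from Lemma~\ref{sketch}. For (O4), that lemma applied to the diagonal of the deleted set shows that $O$ is deleted if and only if $O'$ is.

Consider (O2) for a relation~$r$. The new orbits are the basis relations $s\subseteq r$ of $\inv(\cK)$. The corresponding sets $s'$ from the proof of Lemma~\ref{sketch} partition~$r'$. If $s\subseteq O_1\times O_2$, put
$$
Y_s=Y_{O_1}\cup Y_{O_2},\qquad f_t((\alpha,\beta))=(f_t(\alpha),f_t(\beta)).
$$
Condition (A1) is inherited from $O_1$ and~$O_2$. The two new named relations join $s$ only to $O_1$ and to~$O_2$, respectively, and similarly for~$s'$. They are preserved by the definition of~$f_t$.

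Consider (O3) for a partial parabolic~$e$. Each old orbit $O$ in the domain of $e$ determines a new orbit $O/e=\{\alpha e:\alpha\in O\}$. Every new orbit $R$ arises in this way; fix one $O$ with $R=O/e$, and put
$$
R'=\{\alpha'e':\alpha'\in O'\},\qquad Y_R=Y_O,\qquad f_t(\alpha e)=f_t(\alpha)e'.
$$
By Lemma~\ref{sketch}, for every old orbit $O_1$ and every $t\in\cT(Y_O\cup Y_{O_1})$,
\begin{equation}\label{member}
\beta\in\alpha e\ \Leftrightarrow\ f_t(\beta)\in f_t(\alpha)e',\qquad\alpha\in O,\ \beta\in O_1.
\end{equation}
For $O_1=O$, this shows that $f_t:R\to R'$ is a well-defined bijection. Condition (A1) is inherited from~$O$, and \eqref{member} is (A2) for the new named relation. Finally, let $\beta'\in O'_1$ lie in the domain of~$e'$. Then $O_1$ lies in the domain of~$e$, and by~\eqref{member} the class $\beta'e'$ belongs to $R'$ if and only if $R=O_1/e$. So the sets $R'$ partition the new points.
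\end{proof}

\section{Proofs of Theorems~\ref{lower} and~\ref{upper}}

\begin{proof}[Proof of Theorem~\ref{lower}]
For each sufficiently large even $m$, put $X=X_0$ and $X'=X_\delta$. The graph $X$ is circulant, and $X'$ is not vertex-transitive by Theorem~\ref{intransitive}.

Suppose that a DeepWL algorithm takes time at most $2^h$ on~$X$. Then all structures in this run are reachable. We claim that at every moment the machine is in the same configuration on $X$ and on~$X'$, and that there is an atlas of width $h$ between the current structures. Initially this follows from Lemmas~\ref{start} and~\ref{sketch}. If the claim holds at some moment, then the machine makes the same move in both runs. If this move is an operation, Theorem~\ref{step} gives a new atlas, and the new sketches are equal by Lemma~\ref{sketch}. This proves the claim.

Thus the algorithm does not distinguish $X$ from~$X'$, and the bound follows from~\eqref{size}. For the disjoint unions, let all the groups act trivially on the second copy of~$X$. Its vertices have empty supports, and for them we take $Y_O=\varnothing$ and the identity maps~$f_t$. The rest of the argument is unchanged.
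\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
For the analysis, identify $X$ with a Cayley graph of~$G$, so that $\cX=\WL(X)$ is a circulant scheme. By Theorem~\ref{list}, the algorithm finds all the sets
$$
S_F=\{x\in\mZ_n:\ \chi_F(x)\text{ is contained in the arc set of }X\},
$$
where $F$ is a frame. It outputs the lexicographically least of them. By Theorem~\ref{framecopy}, $\cay(\mZ_n,S_F)\cong X$ for every~$F$. So equal outputs imply isomorphism. The converse holds for every DeepWL algorithm.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cpt}]
Take a polynomial-time decidable property of graphs that is invariant under isomorphism. Run the algorithm of Theorem~\ref{upper} with a polynomial clock, and test the property on the adjacency matrix of $\cay(\mZ_n,S(X))$; reject if no set is produced. By Theorem~\ref{gsw}, this gives a CPT sentence that agrees with the property on all circulant graphs. A class as in the second statement contains the graphs $X$ of Theorem~\ref{lower} and none of the graphs~$X'$. The bound in that theorem is superpolynomial, so the class is not definable in CPT by Theorem~\ref{gsw}.
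\end{proof}

\end{document}
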